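\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cA}{\mathcal{A}}
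\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\hI}{\widehat{I}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}

\begin{document}

\title{The Local Twisted GGP Conjectures Beyond the Tempered Case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 11F70; Secondary 22E50}

\begin{abstract}
The twisted Gan--Gross--Prasad problem compares a representation of $\U(V_K)$ with the Weil representation of the subgroup $\U(V)$. We solve it for all irreducible representations of $\U(V_E)=\GL_n(E)$ over any $p$-adic field, by identifying its Hom and Ext spaces with those of an untwisted problem for $\GL_{N+1}\supset\GL_N$. The conjectured criterion for representations of Arthur type follows. We also prove the archimedean conjecture, and the $p$-adic conjectures on multiplicity one and on generic L-parameters. Over $p$-adic fields, the root number formulas and the case $K\ne E$ rest on N.\,H. Le's theorems for tempered representations and need $p$ to be odd.
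\end{abstract}

\maketitle
\tableofcontents

\section{\bf Introduction}

In \cite{GGP}, Gan, Gross and Prasad attached a restriction problem to a skew-Hermitian space and a pair of quadratic extensions, and conjectured its solution. The tempered $p$-adic case has since been treated by N.\,H. Le. This paper deals with non-tempered representations and with the real field.

Let $F$ be a local field of characteristic $0$ and $E/F$ a quadratic field extension with Galois involution $\sigma$. Fix a nontrivial character $\psi$ of $F$, and a character $\mu$ of $E^\times$ extending $\omega_{E/F}$. For an $n$-dimensional skew-Hermitian space $V$ over $E$, let $\omega_V=\omega_{V,\psi,\mu}$ be the Weil representation of $\U(V)$. Given a quadratic field extension $K/F$ and a representation $\pi$ of $\U(V_K)$, put
\[ m_V(\pi)=\dim\Hom_{\U(V)}(\pi,\omega_V). \]
The group $\U(V_K)$ does not depend on $V$, and sums over $V$ will run over the isomorphism classes of dimension $n$. For $K=E$ the group is $\GL_n(E)$. In that case \cite[Conj.~2.1]{GGP} predicts that $m_V(\pi)\le1$ for all irreducible $\pi$, and that a generic $\pi$ has $m_V(\pi)\neq 0$ for exactly one $V$, which satisfies
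\begin{equation}\label{sign}
\mu(\det V)=\epsilon(1/2,\pi\times{}^\sigma\pi^\vee\times\mu^{-1},\psi_E)\cdot\omega_\pi(-1)^n\cdot\omega_{E/F}(-1)^{n(n-1)/2}.
\end{equation}
There are companion conjectures for $F=\R$, for representations of Arthur type, and for $K\ne E$ \cite[Conj.~6.1, 7.2, 8.3]{GGP}.

The evidence in \cite{GGP} covers $n\le2$, unitary principal series and the Steinberg representation. Chen and Gan \cite{CG} added a family of tempered L-packets for $K\neq E$. The best result known to us is the following.

\begin{thm}[Le {\cite[Thm.~1.2]{L1}, \cite[Thm.~1.2]{L2}}]\label{Le}
Let $F$ be $p$-adic with $p$ odd.

(a) If $K=E$ and $\pi$ is irreducible and tempered, then $\sum_Vm_V(\pi)=1$, and the contributing $V$ satisfies \eqref{sign}.

(b) If $K\ne E$ and $M$ is a tempered L-parameter, then $\sum_V\sum_{\pi\in\Pi_M}m_V(\pi)=1$, and the contributing pair $(V,\pi)$ satisfies \eqref{signK} and \eqref{charK} below.
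\end{thm}

The hypothesis on $p$ is recorded for both parts in the introduction of \cite{L2}.

Our main theorem concerns all irreducible representations of $\GL_n(E)$. Write $\nu=|\det|_E$ and $\pi^\#={}^\sigma\pi\otimes(\mu\circ\det)$. For an irreducible supercuspidal $x$, let $e(x)$ be the real number such that $\nu^{-e(x)}x$ is unitary. Say that $x$ has \emph{type $1$} if $e(x)\in[0,\frac12)+\Z$, and \emph{type $2$} otherwise. Every irreducible $\pi$ is uniquely a product $\pi_1\times\pi_2$ in which the cuspidal support of $\pi_c$ has type $c$.

\begin{thm}\label{main}
Let $F$ be any $p$-adic field, and let $\pi=\pi_1\times\pi_2$ be an irreducible representation of $\GL_n(E)$, factored as above. Choose $N>n$ and irreducible supercuspidals $\rho_1,\rho_2$ such that $\rho_1\times\pi_1$ and $\rho_2\times\pi_2^\#$ are representations of $\GL_{N+1}(E)$ and $\GL_N(E)$. Assume that neither $\rho_c$ is an unramified twist of the other, or of a member of the cuspidal support of $\pi_1$ or $\pi_2^\#$. Then for all $i\ge0$,
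\[ \bigoplus_V\Ext^i_{\U(V)}(\pi,\omega_V)\cong\Ext^i_{\GL_N(E)}(\rho_1\times\pi_1,\ \rho_2\times\pi_2^\#). \]
\end{thm}

For $i=0$, the right side has been determined for all irreducible representations by Chan \cite{C3}, and Pattanayak \cite{Pa} has turned the answer into an algorithm. These results therefore decide the twisted problem too. We shall only use Chan's earlier theorem \cite{C1}, which gives the following.

\begin{thm}\label{arthur}
Let $F$ be any $p$-adic field, and let $\pi$ be a representation of $\GL_n(E)$ with A-parameter $M_A$. Then $\sum_Vm_V(\pi)$ is $1$ if the pair $(M_A,\mu\cdot M_A^\sigma)$ is relevant, and is $0$ otherwise.
\end{thm}

The remaining conjectures are consequences of statements about standard modules.

\begin{thm}\label{standard}
Let $F$ be any $p$-adic field. A standard module $\Pi$ of $\GL_n(E)$ has $\sum_Vm_V(\Pi)=1$ and $\Ext^i_{\U(V)}(\Pi,\omega_V)=0$ for $i>0$. Hence $\sum_Vm_V(\pi)\le1$ for all irreducible $\pi$, with equality if $\pi$ is generic. If $p$ is odd, then \eqref{sign} holds whenever $\pi$ is irreducible and $m_V(\pi)\ne0$.
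\end{thm}

\begin{thm}\label{real}
Let $E/F=\C/\R$, $\psi(x)=e^{2\pi ix}$ and $\mu(z)=(\bar z/z)^\alpha$. Let $\Pi=\chi_1\times\dots\times\chi_n$, where $\chi_j(z)=|z|^{r_j}(\bar z/z)^{k_j/2}$ and $\mathrm{Re}\,r_1\ge\dots\ge\mathrm{Re}\,r_n$. Then $m_V(\Pi)=1$ if $V$ has signature
\[ \big(\#\{j:k_j>\alpha\},\ \#\{j:k_j<\alpha\}\big), \]
and $m_V(\Pi)=0$ otherwise.
\end{thm}

\begin{thm}\label{biquad}
Let $F$ be $p$-adic with $p$ odd, and let $K\ne E$. Every L-parameter $M$ of $\U(V_K)$ satisfies $\sum_V\sum_{\pi\in\Pi_M}m_V(\pi)\le1$, with equality if $M$ is generic. A contributing pair $(V,\pi)$ satisfies \eqref{signK} and \eqref{charK}.
\end{thm}

Together these prove Conjectures 2.1 and 6.1 of \cite{GGP} over $\R$, and Conjectures 2.1, 7.2 and 8.3 over $p$-adic fields with $p$ odd. Theorem \ref{Le} is used only for Theorem \ref{biquad} and for the last sentence of Theorem \ref{standard}. For $p=2$ we do not prove those two statements. We reduce the first to tempered and the second to supercuspidal representations. We do not consider the global conjectures, for which see \cite{W,LWZ}.

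To prove Theorem \ref{main}, we observe that the two branching problems carry filtrations of the same shape, and show that this shape determines a branching problem up to isomorphism (Theorem \ref{rigid}). Several of the other tools are borrowed. The comparison of exponents in \S\ref{S:mackey} follows \cite[Thm.~4.8]{GGP} and Moeglin--Waldspurger \cite{MW}, and the description of the stabilizers is modelled on Offen \cite{O}. The argument of \S\ref{S:cusp} is that of Gelfand--Kazhdan \cite{GK}. It gives an independent proof, for all $p$, of a multiplicity bound found in \cite{L1}. The use of Schwartz homology in \S\ref{S:arch} follows Xue \cite{X}. Ordering segments by their ends, and inserting auxiliary supercuspidals, are devices from the work of Chan and Savin \cite{ChS,C1,C2}. In particular, \cite{C2} proves the untwisted analog of Theorem \ref{standard}.

\section{\bf Mackey Theory: Standard Modules}\label{S:mackey}

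\subsection{\bf Notation}
Regard $G=\U(V_K)$ as a group over $F$. Then $H=\U(V)$ is the group of fixed points of the Galois involution $\theta$. If $K=E$, we have $G=\GL(V)$ and $\theta(g)=(g^*)^{-1}$, and we put $\cV=V$. If $K\ne E$, then $\theta$ is conjugation by the Galois automorphism $\tau$ of $V_K$, and we put $\cV=V_K$.

Let $P=MN$ be a parabolic subgroup, $\xi$ an irreducible tempered representation of $M$, and $s\in X^*(M)\otimes\R$ a point of the closed positive chamber. Let $\xi_s$ be the twist of $\xi$ by the positive character attached to $s$. We call $I(\xi,s)=\Ind_P^G\xi_s$ a standard module. Every irreducible representation is a quotient of one. Parabolic induction and the Jacquet functors $r$ are normalized.

\subsection{\bf Stabilizers}
The group $H$ has finitely many orbits on $P\backslash G$, and every parabolic subgroup contains a $\theta$-stable maximal split torus \cite{HW}. To study one orbit, we conjugate $(P,\xi,s)$ so that the orbit contains the base point. Its stabilizer is then $S=P\cap H$. Choose such a torus $A\subset P$, and a cocharacter $\eta$ of $A$ whose nonnegative weight spaces in $\g$ add up to $\p$. Take $M$ to be the centralizer of $\eta$. Then
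\[ \lambda(t)=\eta(t)\cdot\theta(\eta(t)) \]
is a cocharacter of $H$. Write $V=Y\oplus V_0\oplus Y^*$ according as the weights of $\lambda$ are positive, zero or negative.

\begin{lemma}\label{stab}
(a) $S=S_0\ltimes U$, where $S_0=(M\cap\theta M)^\theta$ centralizes $\lambda$, and $U$ is unipotent with positive $\lambda$-weights. The image of $U$ in $M$ is the unipotent radical of the parabolic subgroup $Q=M\cap\theta P$. On $\lambda(F^\times)$ one has $\delta_S=\delta_P^{1/2}\delta_Q^{1/2}$.

(b) The weights of $\lambda$ on the conormal space $(\g/(\p+\h))^*$ are positive, and $\langle s,\lambda\rangle\ge0$.

(c) If $\lambda$ is trivial, the orbit is open, $S=M^\theta$, and $\xi_s|_S$ is independent of $s$.

(d) For each nonzero $y\in Y^*$, some $z\in\h\cap\mathfrak n\cap\Hom(Y^*,Y)$ has $\langle zy,y\rangle\ne0$.
\end{lemma}

\begin{proof}
Let $\g_{ij}$ and $\cV_{ij}$ be the joint weight spaces of $(\eta,\theta\eta)$. Then $\lambda$ has weight $i+j$ on them, and $\theta\g_{ij}=\g_{ji}$.

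(a) The group $P\cap\theta P$ is the semidirect product of $M\cap\theta M$ and a unipotent group $\widetilde U$, whose Lie algebra is the sum of the $\g_{ij}$ with $i,j\ge0$ not both zero. Put $U=\widetilde U^\theta$. If $x\in\g_{0j}$ with $j>0$, then $x+\theta x\in\mathfrak u$ projects to $x$; this gives the image of $U$. Since $\widetilde{\mathfrak u}=\mathfrak u\otimes_FK$, the modulus of $\lambda(t)$ on $\widetilde U$ is $\delta_S^2$. It differs from $\delta_P\delta_Q$ by the modulus on $\bigoplus_{i>0>j}\g_{ij}$, which is trivial because $\dim\g_{ij}=\dim\g_{-j,-i}$.

(b) We have $\p+\h\supset\p+\theta\p$, so $\g/(\p+\h)$ is a quotient of $\bigoplus_{i,j<0}\g_{ij}$. The cocharacters $\eta$ and $-\theta\eta$ have the same weights on $\cV$, so $-\theta\eta=w\eta$ for some $w$ in the Weyl group of $A$. As $s$ and $\eta$ are both dominant, $\langle s,\lambda\rangle=\langle s,\eta\rangle-\langle s,w\eta\rangle\ge0$.

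(c) Here $\theta P$ is opposite to $P$, so $\p+\h=\g$ and $S=M^\theta$. Each weight space of $\eta$ in $\cV$ carries a nondegenerate $S$-invariant sesquilinear form, namely $\langle x,x'\rangle$ if $K=E$ and $\langle x,\tau x'\rangle$ otherwise. So the determinant of $S$ on it has absolute value $1$.

(d) Choose $x\in\cV_{ij}$ with $i+j>0$ and $\langle y,x\rangle=1$. Put
\begin{equation}\label{zx}
z_x(v)=\langle v,x\rangle x\quad(K=E),\qquad z_x(v)=\langle v,x\rangle\tau x+\langle v,\tau x\rangle x\quad(K\ne E).
\end{equation}
Then $z_x$ lies in $\h\cap\Hom(Y^*,Y)$ and in $\g_{i+j,i+j}\subset\mathfrak n$. The value $\langle z_xy,y\rangle$ is $-1$ in the first case and $-2$ in the second.
\end{proof}

We realize $\omega_V^\vee=\omega_{V,\psi^{-1},\mu^{-1}}$ on the Schwartz space $\mathcal S(Y^*,\omega_{V_0}^\vee)$. For $z\in\h\cap\Hom(Y^*,Y)$, the element $1+z$ acts as multiplication by $\psi(c\langle zy,y\rangle)$, with a fixed $c\in F^\times$. Evaluation at $0$ is a surjection
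\begin{equation}\label{ev}
\omega_V^\vee\longrightarrow(\mu^{-1}\nu^{1/2})\boxtimes\omega_{V_0}^\vee,
\end{equation}
equivariant for the stabilizer of $Y$, which acts on the target through $\GL(Y)\times\U(V_0)$. In particular, $U$ acts trivially on the target.

\subsection{\bf Branching for standard modules}
Let $F$ be $p$-adic. We use smooth homology. Since $\omega_V$ is admissible, $\Ext^i_H(\pi,\omega_V)$ is the dual of $H_i(H,\pi\otimes\omega_V^\vee)$.

\begin{prop}\label{indep}
Up to isomorphism, $H_i(H,I(\xi,s)\otimes\omega_V^\vee)$ does not depend on the point $s$ of the closed positive chamber.
\end{prop}

\begin{proof}
Filter $I(\xi,s)$ by orbits. By Shapiro's lemma, an orbit contributes $H_*(S,\delta_P^{1/2}\delta_S^{-1}\xi_s\otimes\omega_V^\vee)$. The elements $1+z$, with $z\in\h\cap\mathfrak n\cap\Hom(Y^*,Y)$, form a subgroup of $U$ acting trivially on $\xi_s$. By Lemma \ref{stab}(d), the coinvariants of $\omega_V^\vee$ under this subgroup are given by \eqref{ev}. Taking $U$-coinvariants is exact, so by Lemma \ref{stab}(a) the contribution equals
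\begin{equation}\label{orbit}
H_*\big(S_0,\ \delta_P^{1/2}\delta_Q^{1/2}\delta_S^{-1}\otimes r_Q(\xi_s)\otimes(\mu^{-1}\nu^{1/2}\boxtimes\omega_{V_0}^\vee)\big).
\end{equation}
This computation is valid for any smooth representation of $M$ in place of $\xi_s$.

Suppose $\lambda$ is nontrivial, so that $Y\ne0$, and let $\varpi$ be a uniformizer. The central element $\lambda(\varpi)$ of $S_0$ acts trivially on the modulus factor. Its eigenvalues on $r_Q(\xi_s)$ have absolute value $\le1$, by Casselman's criterion and Lemma \ref{stab}(b). On the last factor it is a scalar of absolute value $<1$. So $\lambda(\varpi)-1$ is invertible on the coefficients, and \eqref{orbit} vanishes. The other orbits are open, and their contributions are independent of $s$ by Lemma \ref{stab}(c).
\end{proof}

\section{\bf When $E=K$: Supercuspidal Representations}\label{S:cusp}

In this section and the next, $F$ is any $p$-adic field and $G=\GL_n(E)$, with center $Z$.

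\begin{prop}\label{cusp}
An irreducible supercuspidal $\rho$ satisfies $\sum_Vm_V(\rho)\le1$.
\end{prop}

\begin{proof}
As $\nu$ is trivial on $\U(V)$, we may assume that $\rho$ is unitary.

\emph{Step 1: reduction to integrals of matrix coefficients.} For $v_0\in\rho$ and $\phi_0\in\omega_V$, the compactly supported integral
\[ \ell_{v_0,\phi_0}(v)=\int_H\langle\rho(h)v,v_0\rangle\,\omega_V(h)^{-1}\phi_0\,dh \]
defines an element of $\Hom_H(\rho,\omega_V)$. Let $\mathcal I_V$ be the span of these elements, and fix $v\neq0$. For $\ell\in\Hom_H(\rho,\omega_V)$ and $\ell'\in\mathcal I_V$, put
\[ (\ell,\ell')=\int_{ZH\backslash G}\langle\ell(\rho(g)v),\ell'(\rho(g)v)\rangle\,dg. \]
The integrand has compact support. Unfolding and Schur orthogonality give $(\ell,\ell_{v_0,\phi_0})=c\langle\ell(v_0),\phi_0\rangle$ with $c>0$. So no nonzero $\ell$ is orthogonal to $\mathcal I_V$, and it suffices to prove $\sum_V\dim\mathcal I_V\le1$.

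\emph{Step 2: the kernel.} Let $V_1,V_2$ be skew-Hermitian structures on $E^n$, with groups $H_j$ and Weil representations $\omega_j$. Let $\ell_j=\ell_{v_j,\phi_j}\in\mathcal I_{V_j}$ be nonzero. The distribution $f\mapsto\ell_1\rho(f)\ell_2^*$ on $G$, with values in the sesquilinear forms on $\omega_2\times\omega_1$, is nonzero. It is given by integration against
\[ k(g)(\phi,\phi')=\int_{H_1\times H_2}\langle\rho(h_1gh_2)v_2,v_1\rangle\langle\omega_2(h_2)^{-1}\phi,\phi_2\rangle\langle\omega_1(h_1)^{-1}\phi_1,\phi'\rangle\,dh_1dh_2. \]
To justify this by Fubini's theorem, let $\Xi$ be the Harish-Chandra function of $G$. It dominates the matrix coefficients of $\rho$, and $\int_G|f(g)|\,\Xi(h_1gh_2)\,dg\ll\Xi(h_1)\Xi(h_2)$ for $f\in C_c^\infty(G)$. Moreover $\int_H\Xi(h)|\langle\omega_V(h)\phi,\phi'\rangle|\,dh<\infty$ (cf.\ \cite[\S2.3]{GGP}). Indeed, in the Cartan decomposition of $H$, $\Xi$ cancels the volumes of the double cosets up to logarithmic factors, while the coefficients of $\omega_V$ decay exponentially.

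The $\omega_j$ have countable dimension. Hence $k$ is defined on an $H_1\times H_2$-stable set of full measure, where in operator notation
\[ k(h_1gh_2)=\omega_1(h_1)k(g)\omega_2(h_2). \]

\emph{Step 3: the support.} Define $b$ by $\langle gx,gy\rangle_1=\langle bx,y\rangle_2$. For almost all $g$, the algebra $F[b]=\prod F_i$ is \'etale of degree $n$. Put $E_i=E\otimes_FF_i$, let $b_i\in F_i$ be the components of $b$, and let $T=\prod E_i^1$ be the product of the norm one groups. Then $V_2=\bigoplus L_i$, with $L_i$ a skew-Hermitian line for $E_i/F_i$. The pullback of $V_1$ by $g$ is obtained on scaling the form of $L_i$ by $b_i$.

The restriction of $\omega_2$ to $T$ is the tensor product of the Weil representations of the $L_i$, for $\psi\circ\mathrm{Tr}_{F_i/F}$ and $\mu\circ N_{E_i/E}$. The same holds for $\omega_1$ and the scaled lines, and $k(g)$ is $T$-invariant. If $b_i$ is not a norm from $E_i$, the two Weil representations of the compact group $E_i^1$ have no common character, by the theorem of Moen and Rogawski \cite[Thm.~3.1]{GGP}. So $k(g)=0$ unless $b=a^*a$ for some $a\in E[b]$. In that case $ga^{-1}$ is an isometry $V_2\to V_1$. Since $k\ne0$, we conclude that $\mathcal I_V\ne0$ for at most one $V$.

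\emph{Step 4: the symmetry.} Let $V_1=V_2=V$. Choose a $\sigma$-linear map $\jmath:V\to V$ with $\langle\jmath x,\jmath y\rangle=\langle y,x\rangle$. By transport of structure, there is an antiunitary operator $J$ on $\omega_V$ with
\[ J\omega_V(h)J^{-1}=\omega_V(\jmath h\jmath^{-1}),\qquad J\,\mathsf h(v)J^{-1}=\mathsf h(\jmath v), \]
where $\mathsf h(v)$ is the Heisenberg operator of $v\in V$. Put $g^t=\jmath g^*\jmath^{-1}$ for $g\in G$, and $B^t=JB^*J^{-1}$ for a sesquilinear form $B$. We claim that $k(g^t)=k(g)^t$ almost everywhere.

The claim depends only on $HgH$, and not on the choice of $\jmath$. By Step 3, we may therefore take $g=a\in E[b]$, identify $V$ with $\prod E_i$, and let $\jmath$ be conjugation. Then $a^t=a$. The matrix coefficients of $\mathsf h$ identify $\omega_V\otimes\overline{\omega}_V$ with $\mathcal S(V)$. This turns $k(a)$ into a $T$-invariant distribution on $V$, and $B\mapsto B^t$ into $v\mapsto-\jmath v$. Now $-1\in T$, and an $E_i^1$-invariant distribution on $E_i$ is invariant under conjugation. This last fact is clear if $E_i$ is a field, and is the rank one case of \cite{AGRS} if $E_i$ is split. The claim follows.

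The map $g\mapsto g^t$ is transposition up to an inner automorphism. By \cite{GK}, there is an antiunitary $J_\rho$ with $\rho(g^t)=J_\rho\rho(g)^*J_\rho^{-1}$. With $\ell'_j=J^{-1}\ell_jJ_\rho$, the claim says that $\ell_1'\rho(f)\ell_2'^*=\ell_2\rho(f)\ell_1^*$ for all $f$. Hence $\ell_2$ is proportional to $\ell'_1$. As $\ell_2$ was arbitrary, $\dim\mathcal I_V\le1$.
\end{proof}

\section{\bf When $E=K$: The Generic Case}\label{S:generic}

\subsection{\bf Notation}
Let $G_n=\GL_n(E)$, and let $\cA_n$ be its category of representations of finite length. A \emph{cuspidal} will mean an irreducible supercuspidal. Let $\Wh$ be the exact functor of Whittaker coinvariants. Put
\[ \cT_i(\pi)=\bigoplus_VH_i(\U(V),\pi\otimes\omega_V^\vee),\qquad\pi^\natural(g)=\mu^{-1}(\det g)\,\pi({}^t\bar g^{-1}), \]
and, for representations $\rho,\rho'$ of $G_d$,
\[ [\rho,\rho']_i=H_i(G_d,\rho\otimes\rho'^\natural\otimes\nu^{1/2}). \]
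The functor $\natural$ reverses the order of products, and $\pi^\natural\cong(\pi^\#)^\vee$ for irreducible $\pi$ \cite{GK}. For a cuspidal $x$, set
\[ x^+=\nu^{1/2}x^\#. \]
Then $x$ and $x^+$ have different types. For irreducible $\rho$ and $\rho'$, the Bernstein center shows that $[\rho,\rho']_*=0$ unless $x\mapsto x^+$ carries the cuspidal support of $\rho$ to that of $\rho'$. Call a representation \emph{pure} if all cuspidals in the supports of its subquotients have the same type.

An essentially square-integrable representation $\Delta$ is the irreducible quotient of a product $\nu^{1-l}x\times\dots\times\nu^{-1}x\times x$. We call $x$ its \emph{top}. For $d>0$, the Jacquet module $r_{d,*}\Delta$ is either zero or irreducible, and in the latter case its first factor has top $x$ \cite[\S9]{Z}. A standard module can be written as
\begin{equation}\label{order}
\Delta_1\times\dots\times\Delta_k,\qquad e(\mathrm{top}\,\Delta_1)\ge\dots\ge e(\mathrm{top}\,\Delta_k),
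\end{equation}
because in this order no segment precedes a later one. Note that $(\mathrm{top}\,\Delta_j)^+$ does not lie in the support of $\Delta_{j+1}\times\dots\times\Delta_k$.

\subsection{\bf Products}
We say that homology groups are \emph{built from} certain others if they are obtained from them through the long exact sequences of a finite filtration.

\begin{lemma}\label{product}
For $\pi\in\cA_a$ and $\pi'\in\cA_b$, there is a natural long exact sequence
\[ \dots\to(\cT_*(\pi)\otimes\cT_*(\pi'))_i\to\cT_i(\pi\times\pi')\to\cC_i(\pi,\pi')\to\cdots. \]
If $r_{d,a-d}\pi$ is filtered with quotients $\rho\boxtimes\pi_0$, and $r_{b-d,d}\pi'$ with quotients $\pi_0'\boxtimes\rho'$, then $\cC_*(\pi,\pi')$ is built from the spaces
\[ [\rho,\rho']_*\otimes\cT_*(\pi_0)\otimes\cT_*(\pi_0'),\qquad d\ge1. \]
\end{lemma}

\begin{proof}
This is \cite[Prop.~4.4]{GGP}, summed over $V$. It can also be read off from \eqref{orbit}. The orbit of an $a$-dimensional subspace $X\subset V$ has $Y=X\cap X^\perp$, of dimension $d$ say, and $S_0=G_d\times\U(V')\times\U(V'')$ with $V'=X/Y$ and $V''=X^\perp/Y$. As $V$ and the orbit vary, each pair $(V',V'')$ of dimensions $(a-d,b-d)$ occurs once. The modulus factor in \eqref{orbit} is trivial, and $g\in G_d$ acts on $V/Y^\perp$ by ${}^t\bar g^{-1}$. The open orbits are those with $d=0$. Now apply the K\"unneth formula.
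\end{proof}

In particular, $\cC_*(\pi,\pi')=0$ if $\pi$ and $\pi'$ are pure of the same type. Also
\begin{equation}\label{top}
\cC_*(\Delta,\pi')=0\quad\text{if $(\mathrm{top}\,\Delta)^+$ is not in the support of any subquotient of $\pi'$.}
\end{equation}

\begin{prop}\label{pure}
On pure representations of finite length, $\cT_i=0$ for $i>0$, and $\cT_0$ is naturally isomorphic to $\Wh$.
\end{prop}

\begin{proof}
A cuspidal is projective on restriction to $\U(V)$. By Proposition \ref{cusp} and Lemma \ref{product}, a pure product $I$ of cuspidals therefore has $\cT_i(I)=0$ for $i>0$ and $\dim\cT_0(I)\le1$. Every irreducible pure $\pi$ embeds in such an $I$, and for $i>0$ the map $\cT_{i+1}(I/\pi)\to\cT_i(\pi)$ is onto. Since $\cT_i=0$ for $i>n$, descending induction proves the first assertion. So $\cT_0$ is exact on pure representations.

We next show that $\cT_0(\Delta)\ne0$, by induction on the length of the segment. Let $x$ be the top of $\Delta$. Let $\Delta^-$ be obtained by removing it, so that $\Delta^-$ is the trivial representation of $G_0$ if $\Delta=x$. Suppose $\cT_*(\Delta)=0$. By \eqref{top}, $\cT_*(x^+\times\Delta)=0$. On the other hand, Lemma \ref{product} gives
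\[ \cT_*(\Delta\times x^+)=\cC_*(\Delta,x^+)=[x,x^+]_*\otimes\cT_*(\Delta^-)\ne0. \]
This is impossible, since $\Delta\times x^+\cong x^+\times\Delta$.

A generic irreducible pure representation is a product of such $\Delta$, so $\cT_0$ does not vanish on it. Each $I$ has one generic constituent, and $\dim\cT_0(I)\le1$. Thus $\cT_0$ and $\Wh$ have the same dimension on every irreducible pure representation. An exact linear functor from a category of finite length to finite-dimensional vector spaces is pro-represented by a projective object, and so is determined by these dimensions.
\end{proof}

\subsection{\bf Proof of Theorem \ref{standard}}
Write $\Pi$ as in \eqref{order}. By \eqref{top} and Proposition \ref{pure}, $\cT_*(\Pi)=\bigotimes_j\cT_*(\Delta_j)$ is one-dimensional and lies in degree $0$. Irreducible representations are quotients of standard modules, and generic ones are standard modules \cite[Thm.~9.7]{Z}. This proves all but the last assertion.

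Now let $p$ be odd, let $\pi$ be the Langlands quotient of $I(\xi,s)$, and suppose $m_V(\pi)\neq0$. By Proposition \ref{indep}, $m_V(I(\xi,0))\ne0$. So \eqref{sign} holds for the irreducible tempered representation $I(\xi,0)$, by Theorem \ref{Le}(a). The right side of \eqref{sign}, formed with the L-parameter attached to $(\xi,s)$, is continuous in $s$. Its values are fourth roots of unity, because the root number is that of a conjugate-dual representation. It is therefore constant. \qed

\begin{remark}
Proposition \ref{pure} shows that $m_V$ vanishes on the Speh representations $\mathrm{Sp}(\rho,2)$. This is the assumption made in \cite[Thm.~5.4]{GGP}. By that theorem, \cite[Cor.~5.2]{GGP} and the argument just given, \eqref{sign} holds in general for $p=2$ as soon as it holds for supercuspidals.
\end{remark}

\section{\bf Archimedean Case}\label{S:arch}

Let $E/F=\C/\R$, so that $K=E$. Representations are smooth Fr\'echet representations of moderate growth, and $m_V(\Pi)$ is the dimension of the space of continuous $H$-invariant functionals on $\Pi\hot\omega_V^\vee$. We use the following properties of the Schwartz homology of Chen and Sun \cite{CS}.

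\begin{itemize}
\item It is the Lie algebra homology relative to a maximal compact subgroup. In degree $0$ it is the space of coinvariants, which is Hausdorff if finite-dimensional.
\item Shapiro's lemma holds for Schwartz induction.
\item A representation with a complete decreasing filtration has zero homology if all the graded pieces do.
\item Let $P$ be the Borel subgroup. Then $\Pi=\Ind_P^G\chi$ has a finite filtration indexed by the $H$-orbits. The piece attached to an orbit has a complete decreasing filtration with graded pieces $\ind_S^H(\chi\delta_P^{1/2}\otimes\Sym^k\mathcal N)$, $k\geq0$, where $\mathcal N$ is the complexified conormal space and the induction is unnormalized.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{real}]
Consider an orbit with $\lambda$ nontrivial, and put $X=\chi\delta_P^{1/2}\delta_S^{-1}\otimes\Sym^k\mathcal N$. We claim that $H_*(S,X\otimes\omega_V^\vee)=0$.

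The group $S_0$ is contained in the torus $M$. Let $C$ be its maximal compact subgroup. For a representation $\Omega$ of $S$, the homology of $X\otimes\Omega$ is computed by the complex
\[ \big(\textstyle\bigwedge^\bullet(\mathfrak s/\mathfrak c)\otimes X\otimes\Omega\big)_C. \]
By Cartan's formula, an element of $\mathfrak s$ fixed by $C$ acts on this complex by a null-homotopic map. So the complex is acyclic if such an element acts invertibly.

Filter $\omega_V^\vee=\mathcal S(Y^*,\omega_{V_0}^\vee)$ by the order of vanishing at $0$. The filtration is $S$-stable. Its intersection is the space $\Omega^\flat$ of functions flat at $0$, and it is complete on $\omega_V^\vee/\Omega^\flat$ by Borel's lemma.

The graded pieces are $\Sym^j(Y\otimes_\R\C)\otimes(\mu^{-1}\nu^{1/2}\boxtimes\omega_{V_0}^\vee)$. On each of them, $d\lambda(1)\in\mathfrak s$ is semisimple with finitely many eigenvalues, all of positive real part. Its eigenvalues on $\bigwedge^\bullet(\mathfrak s/\mathfrak c)\otimes X$ have real part $\ge0$, by Lemma \ref{stab}(a) and (b). So it acts invertibly on the complex of each graded piece.

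For $\Omega^\flat$, take $z=\sum z_x$, with $z_x$ as in \eqref{zx} and $x$ running over a basis of $M$-eigenvectors of $Y$. This element of $\mathfrak s$ is fixed by $C$ and is nilpotent on $\bigwedge^\bullet(\mathfrak s/\mathfrak c)\otimes X$. On $\Omega^\flat$ it is multiplication by a nonzero multiple of the definite form $\sum_x|\langle y,x\rangle|^2$, which is invertible. The claim follows.

Thus only the orbits with $\lambda$ trivial contribute. They correspond to the sequences $(L_1,\dots,L_n)$ of isomorphism classes of skew-Hermitian lines with $\bigoplus L_j\cong V$, and their stabilizers $\prod\U(L_j)$ are compact. Hence
\[ H_0(H,\Pi\hot\omega_V^\vee)\cong\bigoplus_{(L_j)}\bigotimes_j(\chi_j\otimes\omega_{L_j}^\vee)_{\U(L_j)}. \]
By the rank one computation in \cite[\S6]{GGP}, the $j$-th factor is $\C$ if $\det L_j=\mathrm{sign}(k_j-\alpha)\cdot i$, and is $0$ otherwise.
\end{proof}

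Every irreducible representation of $\GL_n(\C)$ is a quotient of such a $\Pi$, and every generic one is isomorphic to one. This gives \cite[Conj.~6.1]{GGP} and the multiplicity assertions of \cite[Conj.~2.1]{GGP}. The identity \eqref{sign} follows from the rank one case by the root number computation in \cite[\S5.4]{GGP}.

\section{\bf Comparison with the Untwisted Problem}\label{S:compare}

We return to the notation of \S\ref{S:generic} and prove Theorem \ref{main}.

\subsection{\bf Separating the support}\label{SS:sep}
Divide the cuspidals into two classes, each stable under $x\mapsto\nu x$. Consider the finite length representations of the groups $G_a\times G_b$, $a+b=n$, supported in the first class on $G_a$ and in the second class on $G_b$. Parabolic induction is an equivalence from these onto $\cA_n$, and up to natural isomorphism it does not depend on the order of the two factors. This is a standard consequence of the geometric lemma \cite{BZ} and \cite[\S8]{Z}; the inverse is a direct summand of the Jacquet functor. In particular, it applies to the two types.

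\subsection{\bf Projective objects}
We work in the category of pro-objects of $\cA_n$. A $\delta$-functor with finite-dimensional values extends to it by passage to the inverse limit, which preserves exactness. For a cuspidal $x$, let $\hat x$ be the inverse system $x\otimes\C[u]/(u^k)$, where $g$ acts on the second factor by $\nu(g)^u$.

A \emph{word} is a finite sequence $\gamma=(x_1,\dots,x_r)$ of cuspidals. Put
\[ \hI_\gamma=\hat x_1\times\dots\times\hat x_r,\qquad\cO=\cO_\gamma=\C[[u_1,\dots,u_r]]. \]
The ring $\cO$ acts on $\hI_\gamma$, and $\Wh(\hI_\gamma)$ is free of rank one over it. By second adjointness, $\hI_\gamma$ is projective, and every irreducible representation is a quotient of some $\hI_\gamma$. By the geometric lemma, $\Hom(\hI_\gamma,\hI_{\gamma'})$ is finitely generated over $\cO_\gamma$. It follows that every object of $\cA_n$ has a resolution by finite direct sums of the $\hI_\gamma$.

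The geometric lemma also filters $r_{d,*}\hI_\gamma$ with quotients $\hI_{\gamma'}\hot\hI_{\gamma''}$, where $\gamma'$ runs over the subwords of total degree $d$ and $\gamma''$ is the complementary subword. Likewise, the Bernstein--Zelevinsky derivatives of $\hI_\gamma$ are filtered with quotients $\hI_{\gamma'}\hot\cO_{\gamma''}$.

A \emph{link} in $\gamma$ is an ordered pair $(i,j)$ with $x_j=x_i^+$. It is \emph{forward} if $i<j$. A \emph{matching} is a set $w$ of disjoint links. The elements $u_i-u_j$, $(i,j)\in w$, generate a prime ideal $\mathfrak a_w$ of height $|w|$. This ideal determines $w$, because $(i,j)$ and $(j,i)$ cannot both be links. An $\cO$-module is \emph{made of} a list of matchings if it has a finite filtration whose quotients are the $\cO/\mathfrak a_w$, with $w$ running through the list.

\begin{lemma}\label{pairing}
Let $\alpha,\beta$ be words of the same total degree. Then $[\hI_\alpha,\hI_\beta]_i=0$ for $i>0$. The module $[\hI_\alpha,\hI_\beta]_0$ is made of the matchings of $\alpha\beta$ that use every position and whose links all go from $\alpha$ to $\beta$, each taken once.
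\end{lemma}

\begin{proof}
Frobenius reciprocity, the geometric lemma and the K\"unneth formula reduce us to $[\hat x,\hat y]_*$. This is zero unless $y=x^+$. For $y=x^+$, it is the Koszul homology of $u-u'$ on $\C[[u,u']]$.
\end{proof}

\subsection{\bf Rigidity}

\begin{definition}\label{def}
A \emph{branching functor} consists of the following. First, a linear homological $\delta$-functor $\cF_*$ on each $\cA_n$, with finite-dimensional values, whose value on the trivial representation of $G_0$ is $\C$ in degree $0$. Second, for pure $\kappa$ and arbitrary $\pi$, a long exact sequence
\[ \dots\to\Wh(\kappa)\otimes\cF_i(\pi)\to\cF_i(\kappa\times\pi)\to\cC_i(\kappa,\pi)\to\cdots, \]
natural in $\kappa$ and $\pi$. We require two properties.
\begin{itemize}
\item[(B1)] The vanishing \eqref{top} holds.
\item[(B2)] Let $\alpha$ be a pure word and $\beta$ any word. Then $\cC_i(\hI_\alpha,\hI_\beta)=0$ for $i>0$. The module $\cC_0(\hI_\alpha,\hI_\beta)$ is made of nonempty matchings of $\alpha\beta$, all of whose links end in $\beta$. The one-element matchings in the list are the links from $\alpha$ to $\beta$, each taken once.
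\end{itemize}
\end{definition}

\begin{thm}\label{rigid}
If $\cF_*$ and $\cF'_*$ are branching functors, then $\cF_i(\pi)\cong\cF'_i(\pi)$ for all $\pi\in\cA_n$ and all $i$.
\end{thm}

\begin{proof}
Fix a cuspidal support, and let $\gamma$ run over its orderings. Put $\cM_\gamma=\cF_0(\hI_\gamma)$. We shall describe the modules $\cM_\gamma$, and the maps between them, without reference to $\cF$.

\emph{Step 1: distinguished vectors.} Cut $\gamma$ into pure words $\alpha_1\cdots\alpha_k$, and apply (B2) $k$ times. We find that $\cF_i(\hI_\gamma)=0$ for $i>0$, and we obtain an injection
\begin{equation}\label{inj}
\Wh(\hI_{\alpha_1})\hot\cdots\hot\Wh(\hI_{\alpha_k})\hookrightarrow\cM_\gamma.
\end{equation}
Its source is free of rank one; let $v_\gamma$ generate its image. The cokernel is made of nonempty matchings, and the one-element ones are the forward links of $\gamma$, each taken once. Put
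\[ c_\gamma=\prod_{(i,j)\ \text{forward link}}(u_i-u_j). \]
At a prime of height one, the length of $\cM_\gamma/\cO v_\gamma$ is then the valuation of $c_\gamma$.

\emph{Step 2: $\cM_\gamma$ is torsion-free.} Let $\gamma^1,\gamma^2$ be the subwords of types $1$ and $2$. By \S\ref{SS:sep} there are $\cO$-linear isomorphisms $\hI_\gamma\cong\hI_{\gamma^1\gamma^2}\cong\hI_{\gamma^2\gamma^1}$, where each variable follows its letter. Apply Step 1 to $\gamma^1\gamma^2$, cut into two words. It shows that every associated prime of $\cM_\gamma$ is of the form $\mathfrak a_w$, where all links of $w$ end in $\gamma^2$. Applied to $\gamma^2\gamma^1$, it shows that they all end in $\gamma^1$. So $w$ is empty, and $\cM_\gamma$ is torsion-free of rank one.

The localizations of $\cM_\gamma$ at primes of height one are therefore free. Since $\cO$ is factorial, Step 1 shows that $\cO v_\gamma$ does not depend on the cutting, and that
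\begin{equation}\label{ratio}
\cO v_\gamma=(c_\gamma/c_{\gamma^1\gamma^2})\,\cO v_{\gamma^1\gamma^2}.
\end{equation}

\emph{Step 3: an embedding.} The map \eqref{inj} for $\gamma^1\gamma^2$ is an $\cO$-linear injection $\iota:\Wh(\hI_\gamma)\to\cM_\gamma$. It commutes with morphisms $\hI_\gamma\to\hI_{\gamma'}$ of the form $\phi_1\times\phi_2$. By \S\ref{SS:sep}, these span all morphisms over $\cO_\gamma$, so $\iota$ is natural.

Choose a nonzero element $z$ of the Bernstein center of the block which vanishes on the images of the hyperplanes $u_i=u_j$, for all links $(i,j)$. It acts on $\hI_\gamma$ by a nonzero element of $\cO$ divisible by these $u_i-u_j$. So a power of $z$ kills the cokernel of $\iota$. By Step 2, $\iota^{-1}$ defines embeddings
\[ \cM_\gamma\subset\Wh(\hI_\gamma)[1/z], \]
compatible with all morphisms because $z$ is central. By \eqref{ratio}, $\cO v_\gamma$ becomes $(c_\gamma/c_{\gamma^1\gamma^2})\Wh(\hI_\gamma)$.

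\emph{Step 4: generation.} For an object $X$, let $\cF^\circ(X)\subset\cF_0(X)$ be the sum of the images of the $\cO v_{\gamma'}$ under all morphisms $\hI_{\gamma'}\to X$. The functor $\cF^\circ$ preserves surjections, as the $\hI_{\gamma'}$ are projective.

Let $\pi$ be irreducible, and write its standard module $\Pi$ as in \eqref{order}. By (B1), the natural map $\bigotimes_j\Wh(\Delta_j)\to\cF_0(\Pi)$ is bijective. Choose surjections $\hI_{\alpha_j}\to\Delta_j$. By the exactness of $\Wh$ and the naturality of \eqref{inj}, the module $\cO v_{\alpha_1\cdots\alpha_k}$ maps onto $\cF_0(\Pi)$, and hence onto $\cF_0(\pi)$. Thus $\cF^\circ=\cF_0$ on irreducibles. By right exactness and induction on the length, the same holds for all representations of finite length.

Let $\mathfrak m$ be the maximal ideal of $\cO$. Then $\hI_\gamma/\mathfrak m\hI_\gamma$ has finite length, and $\cF_0$ takes it to $\cM_\gamma/\mathfrak m\cM_\gamma$. Nakayama's lemma now gives $\cF^\circ(\hI_\gamma)=\cM_\gamma$. In view of Step 3,
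\[ \cM_\gamma=\sum_{\gamma'}\ \sum_{\phi:\hI_{\gamma'}\to\hI_\gamma}\phi\Big(\frac{c_{\gamma'}}{c_{\gamma'^1\gamma'^2}}\Wh(\hI_{\gamma'})\Big)\quad\text{inside }\Wh(\hI_\gamma)[1/z]. \]

The right side does not involve $\cF$. So $\cF_0$ and $\cF_0'$ are isomorphic on the full subcategory formed by the $\hI_\gamma$. These objects are acyclic for both functors by Step 1. A resolution of $\pi$ by finite sums of them therefore computes both $\cF_*(\pi)$ and $\cF'_*(\pi)$.
\end{proof}

\subsection{\bf The twisted functor}

\begin{prop}\label{twisted}
$\cT_*$ is a branching functor.
\end{prop}

\begin{proof}
By Proposition \ref{pure}, Lemma \ref{product} and induction on $n$, the spaces $\cT_i$ are finite-dimensional on products of cuspidals. Every irreducible representation is a quotient of such a product, so induction on $i$ extends this to $\cA_n$. The long exact sequence comes from Lemma \ref{product} and Proposition \ref{pure}, and (B1) is \eqref{top}.

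For (B2), we show by induction on the length of a word $\gamma$ that $\cT_i(\hI_\gamma)=0$ for $i>0$, and that $\cT_0(\hI_\gamma)$ is made of all matchings by forward links, each taken once. For one letter this is Proposition \ref{pure}. For $\gamma=\alpha\beta$, the groups $\cC_*(\hI_\alpha,\hI_\beta)$ are built from
\[ [\hI_{\alpha'},\hI_{\beta'}]_*\hot\cT_*(\hI_{\alpha''})\hot\cT_*(\hI_{\beta''}), \]
where $\alpha',\beta'$ are nonempty subwords of the same degree, with complements $\alpha'',\beta''$. By Lemma \ref{pairing} and induction, they vanish in positive degrees. In degree $0$ they account for the matchings by forward links that contain a link from $\alpha$ to $\beta$. The term $\cT_0(\hI_\alpha)\hot\cT_0(\hI_\beta)$ accounts for the others. This completes the induction. It also proves (B2), since a pure word contains no link.
\end{proof}

\subsection{\bf The untwisted functor}
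Let $P_m\subset G_m$ be the mirabolic subgroup. We use the functors $\Phi^\pm,\Psi^\pm$, the derivatives, and the products of representations of $P_m$ with representations of $G_n$, all as in \cite[\S\S3--4]{BZ}.

For representations $\xi,\xi'$ of two mirabolic groups, apply $\Phi^+$ until both are representations of the same $P_m$, and put
\[ \langle\xi,\xi'\rangle_*=H_*(P_m,\xi\otimes\xi'\otimes\nu^{-1/2}). \]
Taking coinvariants under the unipotent radical and applying Shapiro's lemma, as in \cite[3.7]{BZ}, one finds that this pairing is unchanged when $\Phi^+$ is applied to either argument. One finds in the same way that
\begin{equation}\label{psi}
\langle\Psi^+\rho,\Psi^+\rho'\rangle_*=H_*(G_d,\rho\otimes\rho'\otimes\nu^{1/2})
\end{equation}
if $\rho$ and $\rho'$ are representations of the same $G_d$, and that the pairing is $0$ if their degrees differ.

For a representation $\pi$ of $G_n$, let $\cK(\pi)$ be the product $\mathbf 1\times\pi$, where $\mathbf 1$ is the trivial representation of $P_1$. It is the unnormalized compact induction $\ind_{G_n}^{P_{n+1}}(\nu^{-1/2}\pi)$. One has $\Psi^-\cK(\pi)=\pi$ and $\Phi^-\cK(\pi)=\pi|_{P_n}$. So $\cK(\pi)$ is filtered with quotients $(\Phi^+)^j\Psi^+\pi^{(j)}$, $0\le j\le n$. Define
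\[ \cR_*(\pi,\pi')=\langle\cK(\pi),\cK(\pi')\rangle_*. \]
This is symmetric in $\pi$ and $\pi'$. By \eqref{psi}, it is finite-dimensional when they have finite length.

\begin{lemma}\label{remove}
Let $\kappa$ be a representation of $G_t$, $t\ge1$. There are natural embeddings
\begin{align*}
\Wh(\kappa)\otimes(\Phi^+)^{t-1}\cK(\pi)&\hookrightarrow(\kappa\times\pi)|_{P_{t+n}},\\
\Wh(\kappa)\otimes(\Phi^+)^t\cK(\pi)&\hookrightarrow\cK(\kappa\times\pi).
\end{align*}
Up to powers of $\Phi^+$, their cokernels are filtered with quotients $\Psi^+(\kappa^{(i)}\times\pi^{(j)})$, where $0\le i<t$ and $0\le j\le n$. Each pair $(i,j)$ occurs once, except that $(0,0)$ is absent from the first cokernel.
\end{lemma}

\begin{proof}
By \cite[Prop.~4.13]{BZ}, there is an exact sequence
\[ 0\to(\kappa|_{P_t})\times\pi\to(\kappa\times\pi)|_{P_{t+n}}\to\kappa\times(\pi|_{P_n})\to0, \]
whose last term gives the pairs $(0,j)$ with $j\ge1$. Filter $\kappa|_{P_t}$ by the $(\Phi^+)^{i-1}\Psi^+\kappa^{(i)}$, $1\le i\le t$. The same proposition gives $(\Phi^+\xi)\times\pi\cong\Phi^+(\xi\times\pi)$, and shows that $\Psi^+\rho\times\pi$ has derivatives $\rho\times\pi^{(j)}$, $j\ge0$. The piece with $i=t$ is thus the asserted submodule, and the others give the pairs with $0<i<t$. For the second embedding, apply $\Phi^+$ and use the exact sequence
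\[ 0\to\Phi^+((\kappa\times\pi)|_{P_{t+n}})\to\cK(\kappa\times\pi)\to\Psi^+(\kappa\times\pi)\to0.\qedhere \]
\end{proof}

\begin{lemma}\label{pad}
Fix the cuspidal supports of $\pi$ and $\pi'$, which are of finite length.

(a) Let $\rho,\rho'$ be cuspidals such that $\rho\times\pi$ and $\rho'\times\pi'$ are representations of $G_{N+1}$ and $G_N$. Assume that no unramified twist of $\rho^\vee$ is in the support of $\rho'\times\pi'$, and that no unramified twist of $\rho'^\vee$ is in the support of $\rho\times\pi$. Then, naturally in $\pi$ and $\pi'$,
\[ \cR_*(\pi,\pi')\cong H_*\big(G_N,(\rho\times\pi)\otimes(\rho'\times\pi')\big). \]

(b) There is a natural isomorphism $\cR_*(\pi,\pi'^\natural)\cong\cR_*(\pi',\pi^\natural)$.
\end{lemma}

\begin{proof}
(a) By Shapiro's lemma, the right side is $\langle(\rho\times\pi)|_{P_{N+1}},\cK(\rho'\times\pi')\rangle_*$. Apply Lemma \ref{remove} to both arguments. The pieces of the cokernels have $\rho$ or $\rho'$ in their supports, so they contribute nothing by \eqref{psi}.

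(b) Let $\Pi$ and $\Pi'$ be representations of $G_{N+1}$ and $G_N$. The automorphism $g\mapsto{}^t\bar g^{-1}$ preserves the inclusion $G_N\subset G_{N+1}$ and the character $\mu\circ\det$. Hence $H_*(G_N,\Pi\otimes\Pi'^\natural)\cong H_*(G_N,\Pi^\natural\otimes\Pi')$. Take $\Pi=\rho\times\pi$ and $\Pi'=\rho'\times\pi'$, with cuspidals $\rho,\rho'$ whose inertial classes avoid the finitely many excluded ones. By \S\ref{SS:sep}, they commute naturally with the other factors. Then (a) gives $\cR_*(\pi,\pi'^\natural)\cong\cR_*(\pi^\natural,\pi')$, and we conclude by symmetry.
\end{proof}

These constructions are functorial in each variable, so they apply to representations of $G_a\times G_b$ that are not tensor products. By \S\ref{SS:sep}, they define a $\delta$-functor $\cF_*$ on $\cA_n$ with
\[ \cF_*(\pi_1\times\pi_2)=\cR_*(\pi_1,\pi_2^\natural)\qquad\text{for $\pi_c$ of type $c$.} \]

\begin{prop}\label{untwisted}
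$\cF_*$ is a branching functor.
\end{prop}

\begin{proof}
Lemma \ref{pad}(b) interchanges the roles of the two types, so it suffices to consider $\kappa\in\cA_t$ of type $1$. Pair the second embedding of Lemma \ref{remove} with $\cK(\pi_2^\natural)$. This gives the long exact sequence, with $\cC_*(\kappa,\pi_1\times\pi_2)$ built from
\[ H_*\big(G_d,(\kappa^{(i)}\times\pi_1^{(j)})\otimes(\pi_2^\natural)^{(k)}\otimes\nu^{1/2}\big),\qquad i<t. \]
Here $(i,j,k)$ runs over the triples for which the two degrees are equal, and $d$ is their common value.

If $\kappa=\Delta$, each nonzero $\kappa^{(i)}$ with $i<t$ has $\mathrm{top}\,\Delta$ in its support. This gives (B1).

Now take $\kappa=\hI_\alpha$ and $\pi_c=\hI_{\beta^c}$. Filtering the derivatives, we see that $\cC_*$ is built from the $[\hI_{\alpha'\beta'},\hI_{\beta''}]_*$, with power series adjoined in the unused variables. Here $\alpha'$ is a nonempty subword of $\alpha$, and $\beta',\beta''$ are subwords of $\beta^1,\beta^2$. By Lemma \ref{pairing}, $\cC_i=0$ for $i>0$. The module $\cC_0$ is made of the matchings whose links all end in $\beta^2$ and at least one of whose links starts in $\alpha$, each taken once. This gives (B2).
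\end{proof}

\subsection{\bf Proof of Theorem \ref{main}}
By Theorem \ref{rigid} and Propositions \ref{twisted} and \ref{untwisted}, $\cT_i(\pi)\cong\cR_i(\pi_1,\pi_2^\natural)$. Since $\pi_2^\natural\cong(\pi_2^\#)^\vee$, Lemma \ref{pad}(a) with $\rho=\rho_1$ and $\rho'=\rho_2^\vee$ gives
\[ \cT_i(\pi)\cong H_i\big(G_N,(\rho_1\times\pi_1)\otimes(\rho_2\times\pi_2^\#)^\vee\big). \]
Taking duals proves the theorem. \qed

\section{\bf The Conjecture for A-Parameters}

\subsection{\bf Relevance}
An A-parameter of $G_n$ is a sum of irreducible representations $\phi\boxtimes[a]\boxtimes[b]$. Here $\phi$ is a bounded representation of $W_E$, and $[a]$ and $[b]$ are the irreducible representations of dimensions $a$ and $b$ of the Deligne and Arthur $\mathrm{SL}_2$. Relevance was defined in \cite{GGP3} and is recalled in \cite[Def.~7.1]{GGP}. It can be phrased as follows. Two A-parameters are relevant if some summands $\phi\boxtimes[a]\boxtimes[b]$ of the first can be paired off with summands $\phi\boxtimes[a]\boxtimes[b\pm1]$ of the second, in such a way that all the unpaired summands have $b=1$.

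Chan's theorem \cite{C1} states that for representations $\Pi$ of $G_{N+1}$ and $\Pi'$ of $G_N$ of Arthur type, $\Hom_{G_N}(\Pi,\Pi')\ne0$ if and only if their A-parameters are relevant.

\subsection{\bf Proof of Theorem \ref{arthur}}
Write $M^\#=\mu\cdot M^\sigma$. The Speh representation with parameter $\phi\boxtimes[a]\boxtimes[b]$ has cuspidal exponents in $\frac{a+b}2+\Z$. So $\pi_1$ and $\pi_2$ are of Arthur type. Their parameters $M_1$ and $M_2$ collect the summands of $M_A$ with $a+b$ even and odd respectively.

Apply Theorem \ref{main} with $\rho_1,\rho_2$ unitary. Their parameters have $b=1$ and cannot be paired with anything, so they do not affect relevance. By Chan's theorem and Theorem \ref{standard}, $\sum_Vm_V(\pi)$ is $1$ if $(M_1,M_2^\#)$ is relevant, and is $0$ otherwise.

Paired summands have opposite parities of $a+b$. Hence $(M_A,M_A^\#)$ is relevant if and only if $(M_1,M_2^\#)$ and $(M_2,M_1^\#)$ both are. These two conditions are equivalent, as one sees by applying $\#$. \qed

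\medskip
A pairing between $M_1$ and $M_2^\#$ exhibits $M_A$ as the sum of a tempered parameter and of terms $N\boxtimes[b+1]\oplus N^\#\boxtimes[b]$. This is the other form of the condition in \cite[Conj.~7.2]{GGP}. For odd $p$, the space $V$ is the predicted one by Theorem \ref{standard}.

\begin{remark}
The analog of Theorem \ref{arthur} over $\R$ is false. For definite $V$, the Weil representation contains a character of $\U(V)$. This extends to a unitary character of $\GL_n(\C)$, whose A-parameter fails the relevance condition if $n\ge2$.
\end{remark}

\section{\bf When $E\ne K$}

Let $F$ be $p$-adic, put $L=E\otimes_FK$, and fix a nonzero $e\in E$ of trace $0$. For an L-parameter $M$ of $\U(V_K)$, the component group $A_M$ has a basis $a_i$ indexed by the distinct irreducible conjugate-dual summands $M_i$ of sign $(-1)^{n-1}$. A member $\pi$ of $\Pi_M$ corresponds to a character $\chi_\pi$ of $A_M$, normalized as in \cite[\S8.3]{GGP}. With $\psi_{E,e}(x)=\psi(\mathrm{Tr}_{E/F}(ex))$, the formulas of \cite[Conj.~8.3]{GGP} are
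\begin{align}
\mu(\det V)&=\epsilon(1/2,\As_{L/E}(M)\mu^{-1},\psi_E)\cdot\det(\As_{L/E}(M))(e)\cdot\omega_{K/F}(e^2)^{n(n-1)/2},\label{signK}\\
\chi_\pi(a_i)&=\epsilon\big(1/2,\Ind_L^E(M_i^\tau\otimes(M/M_i))\mu^{-1},\psi_{E,e}\big).\label{charK}
\end{align}

\begin{proof}[Proof of Theorem \ref{biquad}]
Write
\[ M=M(s)=M_0\oplus\bigoplus_j\big(N_j|\cdot|^{s_j}\oplus{}^\sigma\!N_j^\vee|\cdot|^{-s_j}\big),\qquad s_1>\dots>s_k>0, \]
with $M_0$ and the $N_j$ tempered. Let $\xi_j$ be the representation of a general linear group with parameter $N_j$. For $\pi_0\in\Pi_{M_0}$, let $I(\pi_0,s)$ be the standard module induced from $\xi_1\nu^{s_1}\boxtimes\dots\boxtimes\xi_k\nu^{s_k}\boxtimes\pi_0$. We use three properties of the local Langlands correspondence, for which see \cite{GI}.
\begin{itemize}
\item The packet $\Pi_M$ consists of the Langlands quotients of the $I(\pi_0,s)$. One has $A_M=A_{M_0}$, and the quotient of $I(\pi_0,s)$ has character $\chi_{\pi_0}$.
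\item The representation $I(\pi_0,0)$ is the multiplicity-free direct sum of those members of the tempered packet $\Pi_{M(0)}$ whose characters restrict to $\chi_{\pi_0}$ on $A_{M_0}$.
\item If $M$ is generic, all the $I(\pi_0,s)$ are irreducible \cite[Prop.~9.1]{GI}.
\end{itemize}
Proposition \ref{indep} and Theorem \ref{Le}(b) give
\[ \sum_V\sum_{\pi_0}m_V(I(\pi_0,s))=\sum_V\sum_{\pi_0}m_V(I(\pi_0,0))=1. \]
This proves the inequality, and the equality for generic $M$.

The contributing $V$ and $\chi_{\pi_0}$ are those given by \eqref{signK} and \eqref{charK} for $M(0)$, with $a_i\in A_{M_0}$. The right sides of these formulas, formed with $M(s)$, are continuous in $s$. They take finitely many values, since the representations in them are conjugate-dual. So they agree for $M(0)$ and for $M$.
\end{proof}

The hypothesis on $p$ entered this proof only through Theorem \ref{Le}(b). Thus for every $p$, \cite[Conj.~8.3]{GGP} is equivalent to its tempered case.

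\end{document}
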